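\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\pn}{pn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\ce}{ce}
\DeclareMathOperator{\odd}{odd}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1: #2.}}

\title{Path and cycle decompositions of graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gir\~ao, Granet, K\"uhn and Osthus proved asymptotic versions of the decomposition conjectures of Gallai and Haj\'os for graphs of linear minimum degree. We show that it is enough for the minimum degree to tend to infinity, however slowly. Let $G$ be a graph on $n$ vertices with minimum degree $\delta$ and domination number $\gamma$.
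\begin{enumerate}[label=(\roman*)]
\item $G$ decomposes into at most $\lfloor n/2\rfloor+\gamma\le n/2+O(n\log\delta/\delta)$ paths.
\item If $G$ is Eulerian, then it decomposes into at most $(1/2+o(1))n$ cycles.
\item $G$ decomposes into at most $(3/2+o(1))n$ cycles and edges.
\end{enumerate}
Here $o(1)\to0$ as $\delta\to\infty$. The leading constants are optimal, and so is the error term in (i), up to the logarithm. Obtaining $n/2+o(n)$ in (ii) for some fixed minimum degree is equivalent to the full conjecture of Haj\'os.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

How many paths or cycles are needed to partition the edges of a graph? If both are allowed, then the answer was given by Lov\'asz.

\begin{thm}[\cite{Lov}]\label{thm:Lov}
Every graph on $n$ vertices has a decomposition into at most $\lfloor n/2\rfloor$ paths and cycles.
\end{thm}

Two conjectures recorded in \cite{Lov} predict essentially the same bound when only one kind of piece is allowed. A graph is \emph{Eulerian} if all its degrees are even.

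\begin{conjecture}[Gallai]\label{conj:Gallai}
Every connected graph on $n$ vertices has a decomposition into at most $\lceil n/2\rceil$ paths.
\end{conjecture}

\begin{conjecture}[Haj\'os]\label{conj:Hajos}
Every Eulerian graph on $n$ vertices has a decomposition into at most $\lfloor (n-1)/2\rfloor$ cycles.
\end{conjecture}

Both are open. For paths, Donald \cite{Don} obtained the bound $\lfloor 3n/4\rfloor$, and the best general bound is $\lfloor 2n/3\rfloor$, due to Dean and Kouider \cite{DK} and Yan \cite{Yan}. Conjecture~\ref{conj:Gallai} has been established in a number of special classes; see \cite{BHMSS} for a recent account. We will use the following case, which is due to Pyber and was extended in \cite{Fan,BS}.

\begin{thm}[\cite{Pyb}]\label{thm:Pyber}
If the vertices of even degree in an $n$-vertex graph induce a forest, then the graph has a decomposition into at most $\lfloor n/2\rfloor$ paths.
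\end{thm}

For cycles, even a linear bound, conjectured by Erd\H{o}s and Gallai, was out of reach for sixty years. After the bounds $O(n\log\log n)$ of Conlon, Fox and Sudakov \cite{CFS} and $O(n\log^*n)$ of Buci\'c and Montgomery \cite{BM}, it was proved in 2026 by OpenAI and by Kim.

\begin{thm}[\cite{OAI,Kim}]\label{thm:EG}
There is a constant $C_0$ such that every graph on $n$ vertices has a decomposition into at most $C_0n$ cycles and edges.
\end{thm}

Erd\H{o}s \cite{Erd} observed that $C_0\ge 3/2$. Gir\~ao, Granet, K\"uhn and Osthus determined the correct leading constants in all three problems for graphs of linear minimum degree.

\begin{thm}[\cite{GGKO}]\label{thm:GGKO}
Fix $\alpha>0$, and let $G$ be a graph on $n$ vertices with $\delta(G)\ge\alpha n$. Then $G$ has a decomposition into at most $n/2+o(n)$ paths, and one into at most $3n/2+o(n)$ cycles and edges. If $G$ is Eulerian, then it has one into at most $n/2+o(n)$ cycles.
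\end{thm}

They suggested that the linear degree condition should not be needed. As far as we know, it has not previously been weakened.

\subsection{New results}

We replace the linear minimum degree in Theorem~\ref{thm:GGKO} by a large constant. For paths we prove an explicit bound which holds for all graphs. The \emph{domination number} $\gamma(G)$ is the least size of a vertex set which contains or is adjacent to every vertex.

\begin{thm}\label{thm:paths}
Every graph $G$ on $n$ vertices has a decomposition into at most $\lfloor n/2\rfloor+\gamma(G)$ paths. In particular, if $G$ has minimum degree $\delta$, then it has a decomposition into at most
\[
\frac n2+\frac{1+\ln(\delta+1)}{\delta+1}\,n
\]
paths.
\end{thm}

For linear minimum degree, the error term $o(n)$ of Theorem~\ref{thm:GGKO} thus becomes $O(\log n)$. For even $\delta$, disjoint copies of $K_{\delta+1}$ require $\frac n2+\frac{\gamma}{2}=\frac n2+\frac{n}{2(\delta+1)}$ paths. So the first error term is optimal up to a constant factor, and the second up to a logarithmic factor. Theorem~\ref{thm:paths} also confirms Conjecture~\ref{conj:Gallai} for graphs of odd order with a dominating vertex.

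\begin{thm}\label{thm:cycles}
For every $\eps>0$ there is $D$ such that every graph $G$ on $n$ vertices with $\delta(G)\ge D$ satisfies the following.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $G$ is Eulerian, then it has a decomposition into at most $(1/2+\eps)n$ cycles.
\item $G$ has a decomposition into at most $(3/2+\eps)n$ cycles and edges.
\end{enumerate}
\end{thm}

Both constants are best possible. We do not prove Conjecture~\ref{conj:Gallai} or~\ref{conj:Hajos} in full. However, Theorem~\ref{thm:cycles}(i) covers every range of minimum degrees short of the full conjecture: a bound of $n/2+o(n)$ for a single fixed $D$ would already imply Conjecture~\ref{conj:Hajos} (see Proposition~\ref{prop:equiv}).

The proof of Theorem~\ref{thm:paths} is short, and builds on the switching argument of Lov\'asz \cite{Lov}. The proof of Theorem~\ref{thm:cycles} uses Theorem~\ref{thm:EG} to bound error terms. It also uses several devices from Kim's proof \cite{Kim}: deleting cycles which are heavy with respect to the degrees, grouping degrees into windows, splitting along a depth-first search forest, and linking paths of length two into a cycle. Closing the paths given by Theorem~\ref{thm:Lov} through reserved random vertex sets goes back to \cite{CFS,BM}, and sparse reserved subgraphs appear in \cite{GGKO,Kim}. The arguments of \cite{CFS,BM,Kim} lose constant factors, and our task is to avoid every such loss. One tool for this is an affine plane; affine planes were applied to decompositions into trees in \cite{BHMSS}.

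\subsection{Organisation of the paper}

Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:notation} fixes notation. Section~\ref{sec:prelim} contains the auxiliary lemmas. Theorems~\ref{thm:paths} and~\ref{thm:cycles}(i) are proved in Section~\ref{sec:proofs}. In Section~\ref{sec:conclusion} we deduce Theorem~\ref{thm:cycles}(ii) and discuss optimality.

\section{Proof overview of the main theorems}\label{sec:overview}

For Theorem~\ref{thm:paths}, we delete a star at each vertex of a dominating set so that Theorem~\ref{thm:Pyber} applies, and then put the stars back. By Lov\'asz's argument, restoring a star does not change the number of pieces, but it may close some paths into cycles through the centre. The new observation is that \emph{any} number of cycles through a common vertex can be turned into paths at the cost of \emph{one} additional path.

For Theorem~\ref{thm:cycles}(i), each vertex has a budget of half a cycle, which it may spend only once.

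\step{1}{Reserving a graph $\Gamma$}
We set aside a random graph $\Gamma$ in which most vertices have the same large constant degree. Any subgraph of $\Gamma$ with few odd degrees will be cheap to decompose.

\step{2}{Removing heavy cycles}
After deleting few cycles, no cycle passes through many more than $a$ vertices of degree at most $a$, for any large $a$. We sort the vertices into narrow \emph{scales} according to their remaining degree.

\step{3}{Covering the edges at vertices of small degree}
Step 2 may leave many vertices with bounded degree. Their edges to a few popular vertices essentially form complete bipartite graphs, and these use up their budget. Their other edges are covered by long cycles with the help of $\Gamma$.

\step{4}{Separating the scales}
Apart from edges at a few exceptional vertices, each vertex sends at most one edge to a much higher scale. We cover these edges by long cycles.

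\step{5}{Decomposing each scale}
Each scale splits into almost disjoint pieces in which most degrees are nearly linear in the order of the piece. We decompose such a piece, of order $m$ say, as follows. We distribute its vertices among the points of an affine plane of large constant order $q$, and apply Theorem~\ref{thm:Lov} within each line. This gives about $m/2q$ paths per line. Paths in parallel lines are disjoint, so we can join $q-1$ of them into one cycle through the remaining parallel line. The $q(q+1)$ lines then yield about $\frac{q+1}{q-1}\cdot\frac m2$ cycles.

\section{Notation and probabilistic tools}\label{sec:notation}

Graphs are finite and simple. We write $|G|$ for the order of $G$, and $\odd(G)$ for the number of its vertices of odd degree. We write $G\setminus E$ for the graph obtained by deleting a set $E$ of edges. Let $\pn(G)$, $\cn(G)$ and $\ce(G)$ be the least number of pieces in a decomposition of $G$ into paths, into cycles, and into cycles and edges, respectively.

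If $G$ is Eulerian, then $\cn(G)\le\ce(G)$. Indeed, the single edges of a decomposition form an Eulerian graph, which splits into no more cycles than it has edges.

Theorem~\ref{thm:Lov} implies that a graph $G$ with all degrees odd decomposes into $|G|/2$ paths, with each vertex an end of exactly one. By attaching a pendant edge to each vertex of even degree, we obtain the following.
\begin{equation}\label{eq:Lov}
\parbox{0.85\linewidth}{\itshape A graph $G$ with $g$ vertices of even degree decomposes into at most $(|G|+g)/2$ paths such that each vertex is an end of at most two of them.}
\end{equation}

We use the inequalities of Markov and Chebyshev, and Chernoff's bound \cite[Chapter~2]{JLR}: a sum $X$ of independent indicator variables with mean $\mu$ satisfies $\mathbb P[|X-\mu|\ge\lambda]\le2\exp(-\lambda^2/(2\mu+\lambda))$.

\section{Preliminary results}\label{sec:prelim}

\subsection{Switching}

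We first recall the construction of Lov\'asz \cite{Lov}. Let $\cD$ be a set of edge-disjoint paths, let $v$ be a vertex and let $Y$ be a set of other vertices. Suppose that for each $y\in Y$ we have fixed a path $P_y\in\cD$ with end $y$. If $y\in Y$ and $v\in P_y$, let $f(y)$ be the neighbour of $v$ on the part of $P_y$ between $y$ and $v$. Otherwise $f(y)$ is undefined. The edge $vf(y)$ determines $P_y$ and the side of $v$ on which $y$ lies, so $f$ is injective.

Let $vu$ be an edge not covered by $\cD$. Then $u$ is not a value of $f$. So iterating $f$ gives a sequence of distinct vertices $u=u_0,u_1,\dots,u_h$ with $f(u_h)$ undefined, and different edges $vu$ give disjoint sequences. To \emph{switch} along the sequence, we replace the edge $vu_{i+1}$ of $P_{u_i}$ by $vu_i$ for each $i<h$. The result is a path on the same vertex set, whose end $u_i$ has been replaced by $u_{i+1}$. (If both ends of a path are involved, then the two changes occur on different sides of $v$.) Afterwards $vu_h$ is uncovered instead of $vu$.

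\begin{lm}[\cite{Lov}]\label{lm:star}
Let $E$ be a set of edges of $G$ at a vertex $v$, and suppose that every vertex of $N_G(v)$ has odd degree in $G\setminus E$. Then $G$ decomposes into $\pn(G\setminus E)$ paths and cycles, where all the cycles contain $v$.
\end{lm}

\begin{proof}
Let $\cD$ be a smallest path decomposition of $G\setminus E$. Every vertex of odd degree is an end of a path, so we may take $Y=N_G(v)$. Switch along the sequences of all edges of $E$. Each sequence ends in some $y\in Y$ with $v\notin P_y$, and we append $vy$ to $P_y$. A path extended at one end remains a path, and a path extended at both ends becomes a cycle through $v$.
\end{proof}

The next lemma is the key to Theorem~\ref{thm:paths}.

\begin{lm}\label{lm:spare}
If $H$ is the union of $q$ edge-disjoint cycles with a common vertex, then $\pn(H)\le q+1$.
\end{lm}

\begin{proof}
We maintain a decomposition of $H$ into a path $Q$ with a distinguished end $v$, a set $\cD$ of paths, and a set $\cF$ of the given cycles. We require that $|\cD|+|\cF|=q$ and that
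\begin{enumerate}[label=(\alph*)]
\item $v$ lies on every cycle in $\cF$;
\item every vertex of $Q-v$ is an end of a path in $\cD$.
\end{enumerate}
Initially $Q$ consists of the common vertex and $\cD$ is empty. It suffices to show that we can decrease $|\cF|$ whenever $\cF\neq\emptyset$.

Take $C\in\cF$ and an edge $vu$ of $C$. Remove $C$ from $\cF$ and add the path $C-vu$ to $\cD$. Now $v$ is an end of a path in $\cD$, and this remains true below. The edge $vu$ is uncovered, and $u$ has just become an end of a new path. Switch along the sequence of $vu$, with $Y=V(Q)\setminus\{v\}$, and let $y$ be the last term of this sequence. It remains to cover $vy$.

\emph{Case 1: $y\in Q$.} Then $v\notin P_y$, and we append $vy$ to $P_y$.

\emph{Case 2: $y\notin Q$ and $y$ lies on every cycle in $\cF$.} We append $vy$ to $Q$ and make $y$ the distinguished end.

\emph{Case 3: $y\notin Q$ and some $C'\in\cF$ avoids $y$.} Choose an edge $vu'$ of $C'$. Remove $C'$ from $\cF$ and add the path $C'-vu'+vy$ to $\cD$. Now $vu'$ is uncovered, and $u'$ has just become an end of a new path. We repeat the switching and the case distinction with $u'$ in place of $u$.

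In each round, the number of paths in $\cD$ ending at a vertex can drop only at $u$, and only by the one end that $u$ has just gained. So (b) is preserved. This includes Case 2, as the old vertex $v$ is an end of a path in $\cD$. Condition (a) is clearly preserved. Since Case 3 decreases $|\cF|$, we eventually reach Case 1 or 2.
\end{proof}

\subsection{Graphs without long cycles}

Part (i) of the next lemma is a standard separator argument, and is used in a similar form in \cite{Kim}.

\begin{lm}\label{lm:DFS}
Let $L\ge2$ be an integer and let $H$ be a graph with no cycle longer than $L$.
\begin{enumerate}[label=\upshape(\roman*)]
\item For every integer $M\ge L$, there is a decomposition of $H$ into subgraphs of order at most $3M$ which cover $V(H)$ and whose orders sum to at most $(1+L/M)|H|$.
\item Suppose that $H$ is bipartite with classes $X$ and $Z$. Then there are sets $A(z)$ of size at most $L$, for $z\in Z$, such that all but at most $|Z|$ non-isolated vertices $x\in X$ have a neighbour $z$ with $N(x)\subseteq A(z)$.
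\end{enumerate}
\end{lm}

\begin{proof}
Take a depth-first search forest. Every edge joins a vertex to one of its $L-1$ nearest ancestors. Let $A(v)$ consist of $v$ and these ancestors of $v$.

For (i), suppose that some vertex has at least $M$ proper descendants, and let $v$ be a deepest such vertex. Each subtree rooted at a child of $v$ has at most $M$ vertices. So some of these subtrees have a union $U$ with $M\le|U|\le2M$. The edges meeting $U$ form a graph on $U\cup A(v)$. We split off this graph, delete $U$ and repeat. This happens at most $|H|/M$ times, and then every component has at most $M$ vertices.

For (ii), at most $|Z|$ vertices of $X$ have a child. Any other non-isolated $x\in X$ has a parent $z$, and $N(x)\subseteq A(z)$.
\end{proof}

\begin{lm}\label{lm:twins}
Let $H$ be bipartite with classes $X$ and $Z$, and suppose that every vertex of $X$ has even degree at most $k$. Then, for every integer $L\ge2$,
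\[
\ce(H)\le |X|/2+k|X|/L+2k^22^L|Z|.
\]
\end{lm}

\begin{proof}
Remove cycles longer than $L$ for as long as possible. This takes at most $k|X|/L$ cycles. Apply Lemma~\ref{lm:DFS}(ii) to the remainder. The exceptional vertices of $X$ meet at most $k|Z|$ edges. The other non-isolated vertices of $X$ have at most $2^L|Z|$ distinct neighbourhoods.

Split the vertices with a given neighbourhood, of even size $a$ say, into groups of size $a$. Fewer than $k$ of them are left over, and we take their edges as single edges. Each group gives a copy of $K_{a,a}$, with classes $\{x_i\}$ and $\{z_i\}$ indexed by $\mathbb Z_a$. Pairing up consecutive matchings $\{x_iz_{i+j}:i\in\mathbb Z_a\}$ decomposes this copy into $a/2$ cycles.
\end{proof}

\begin{lm}\label{lm:Gamma}
Let $s\ge2$ be an integer, and let $X$ and $W$ be disjoint sets with $|X|\le n$ and $|W|\le n/s^{12}$. Suppose that for each $x\in X$ we are given $s$ disjoint subsets of $W$, each of size at least $s^{12}$. Form $\Gamma$ by joining $x$ to one uniformly random vertex from each of its sets, with all choices independent. Then, with probability at least $1/2$, every $\Gamma'\subseteq\Gamma$ satisfies $\ce(\Gamma')\le\odd(\Gamma')+6n/s$.
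\end{lm}

\begin{proof}
For distinct $z,z'\in W$, let $\mu(z,z')$ be the number of their common neighbours in $\Gamma$. Put $\mu(z)=\max_{z'\ne z}\mu(z,z')$ and $m_z=\mathbb E\,d_\Gamma(z)$, so $\sum_zm_z\le sn$. Each $\mu(z,z')$ is a sum of independent indicators. Its mean is at most $s^{-12}m_z$, and these means sum over $z'$ to at most $sm_z$. Hence
\[
\mathbb E\,\mu(z)^2\le\sum_{z'\neq z}\mathbb E\,\mu(z,z')^2\le sm_z+s^{-11}m_z^2.
\]
By the Cauchy--Schwarz inequality,
\[
\mathbb E\sum_z\mu(z)\le\sum_z\bigl(\sqrt{sm_z}+s^{-11/2}m_z\bigr)\le s\sqrt{|W|n}+s^{-9/2}n\le 2n/s^4.
\]
So $\sum_z\mu(z)\le4n/s^4$ with probability at least $1/2$. Assume that this holds.

Given $\Gamma'$, remove cycles longer than $s^2$ for as long as possible. This takes at most $n/s$ cycles. By Lemma~\ref{lm:DFS}(ii), at most $|W|+s^2\sum_z\mu(z)\le5n/s^2$ vertices of $X$ still have degree at least two. Thus at most $5n/s+\odd(\Gamma')$ edges remain.
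\end{proof}

\subsection{Tying paths together}

The next lemma is a variant of a lemma of Kim \cite[Section~4]{Kim}.

\begin{lm}\label{lm:link}
Let $\cP$ be a set of $m$ vertex-disjoint paths of length one or two in a graph on $n$ vertices. For each end $v$ of these paths, let $E(v)$ be a set of at least $d$ edges at $v$, where $dm\ge400n$. Then, for some $\ell\ge dm/(200n)$, there is a cycle consisting of $\ell$ paths of $\cP$ and at most $3\ell$ edges from the sets $E(v)$.
\end{lm}

\begin{proof}
Note that $d\ge800$. We may assume that $|E(v)|=d$ for all $v$. Let $N(v)$ be the set of vertices joined to $v$ by $E(v)$. Keep each path independently with probability $1/2$, and call a vertex a \emph{centre} if it lies on no kept path.

If $v$ is an end of $P$, then the number of centres in $N(v)\setminus V(P)$ is independent of whether $P$ is kept. It has mean at least $(d-2)/2$ and variance at most $3d/4$, so it is less than $d/4$ with probability at most $1/4$. Thus, for some outcome, at least $m/4$ kept paths have at least $d/4$ centres in $N(v)$ for both of their ends $v$. Discard all other paths.

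Let $\lambda=dm/(64n)\le d/8$. Repeatedly discard a centre which lies in $N(v)$ for fewer than $\lambda$ ends $v$ of remaining paths, or a path with an end $v$ such that fewer than $d/8$ centres remain in $N(v)$. The first operation destroys fewer than $\lambda n$ incidences in total, and each discarded path accounts for more than $d/8$ of them. So fewer than $m/8$ paths are discarded in this process.

Take a path $z_0P_1z_1P_2\cdots$ which alternates between remaining centres and remaining paths, joined by edges from the sets $E(v)$, and which cannot be extended. Suppose that it finishes at an end $v$ of some $P_j$. Then it contains the at least $\lambda$ remaining centres in $N(v)$. Joining $v$ to the earliest of them gives a cycle through at least $\lambda$ paths. Suppose instead that it finishes at $z_j$. Then it contains at least $\lambda$ ends $v$ with $z_j\in N(v)$. Joining $z_j$ to the earliest of them gives a cycle through at least $\lambda/2-1$ whole paths. In both cases the cycle consists of $\ell\ge\lambda/2-1\ge dm/(200n)\ge2$ paths and at most $2\ell+2$ further edges.
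\end{proof}

\begin{lm}\label{lm:cover}
Let $d\ge10^6$. Let $\cQ$ be a set of edge-disjoint paths of length one or two in a graph on $n$ vertices, with each vertex on at most $d^{1/4}$ of them. For each end $v$ of these paths, let $E(v)$ be a set of at least $d$ edges at $v$, none of which lies on a path of $\cQ$. Then there are edge-disjoint cycles, formed from paths of $\cQ$ and altogether at most $3|\cQ|$ edges from the sets $E(v)$, such that the number of cycles plus the number of uncovered edges of $\cQ$ is at most $300nd^{-1/4}$.
\end{lm}

\begin{proof}
Put $t=d^{1/4}$, so $|\cQ|\le tn/2$. Call $v$ \emph{exhausted} once more than $d/2$ edges of $E(v)$ have been used. While there are at least $n/\sqrt d$ vertex-disjoint uncovered paths with no exhausted end, Lemma~\ref{lm:link} gives a new cycle which covers at least $\sqrt d/400$ of them. We obtain at most $200n/t$ cycles, and use at most $3|\cQ|$ edges from the sets $E(v)$. So at most $6tn/d$ vertices become exhausted. At the end, some set of at most $3n/\sqrt d+6tn/d$ vertices meets all uncovered paths. These paths therefore have at most $18n/t$ edges.
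\end{proof}

Following \cite{CFS}, call a graph $J$ \emph{$\rho$-cut-dense} if $e(A,A')\ge\rho|A||A'|$ for every partition $A\cup A'$ of $V(J)$.

\begin{lm}\label{lm:route}
Let $J$ be a $\rho$-cut-dense graph on $a$ vertices, where $0<\rho\le1$. Consider a list of pairs of vertices in which each vertex appears at most $u$ times, where $1\le u\le\rho^3a/500$. Then the pairs can be joined by edge-disjoint paths.
\end{lm}

\begin{proof}
We join the pairs one by one, by paths with at most $6/\rho$ vertices. A vertex is \emph{full} once it is an inner vertex of at least $\rho a/20$ paths, and we do not use it as an inner vertex again. At any time there are at most $60u/\rho^2\le\rho a/8$ full vertices, and each vertex meets at most $u+\rho a/10+2\le\rho a/8$ used edges.

Delete the used edges, and the full vertices outside the current pair. The remaining graph has minimum degree at least $\rho a/2$. It is connected, since a component $A$ with $|A|\le a/2$ would send at most $|A|\rho a/4$ edges to the rest of $J$. Each vertex has at most three neighbours on a shortest path, so such a path has at most $6/\rho$ vertices.
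\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Path decompositions}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Let $\{x_1,\dots,x_\gamma\}$ be a smallest dominating set and let $G_0=G$. For $i=1,\dots,\gamma$, obtain $G_i$ from $G_{i-1}$ by deleting all edges from $x_i$ to its neighbours of even degree. Then every vertex of $N_{G_{i-1}}(x_i)$ has odd degree in $G_i$. By Lemmas~\ref{lm:star} and~\ref{lm:spare}, we have $\pn(G_{i-1})\le\pn(G_i)+1$.

In step $i$, only $x_i$ can change from odd to even degree. So every vertex outside the dominating set has odd degree in $G_\gamma$. Moreover, if $i<j$ and $x_ix_j\in E(G_\gamma)$, then $x_i$ has odd degree from step $j$ onwards. Hence the vertices of even degree in $G_\gamma$ are independent, and $\pn(G_\gamma)\le\lfloor n/2\rfloor$ by Theorem~\ref{thm:Pyber}. This proves the first statement. The second follows from the classical bound $\gamma(G)\le n(1+\ln(\delta+1))/(\delta+1)$, see \cite[Theorem~1.2.2]{AS}.
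\end{proof}

\subsection{Graphs in which most degrees are nearly linear}

The following lemma will be applied to the pieces in Step 5 of the overview.

\begin{lm}\label{lm:dense}
For every $\eps>0$ there are $c\in(0,1)$ and $C,d_0\ge1$ such that the following holds for all $d\ge d_0$. Let $G$ be a graph on $n\le d^{1+c}$ vertices, of which $b$ have odd degree or degree less than $d$. Then $\ce(G)\le(1/2+\eps)n+Cb$.
\end{lm}

\begin{proof}
Choose a prime $q$ with $\frac{q+1}{q-1}\le1+\eps$, and put $c=10^{-5}q^{-2}$. If $b=n$, then Theorem~\ref{thm:EG} applies. Otherwise $n>d$, so we may assume that $n$ is large. In this proof, implied constants depend only on $\eps$. We show that $\ce(G)\le(1+\eps)n/2+O(b)+o(n)$.

Fix an affine plane of order $q$. It has $q^2$ points and $q+1$ parallel classes. Each class partitions the points into $q$ lines of size $q$, and any two points lie on exactly one line.

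\step{1}{Choosing hubs and reserving a graph $\Gamma$}
Let $\beta=n^{-2c}$. Repeatedly delete vertices of degree less than $\beta n$. Let $B$ be the set of deleted vertices and $K$ the set of remaining ones. At most $\beta n^2$ edges meet $B$, and $d\ge n^{1-c}$. So $|B|\le b+2n^{1-c}$.

Put $m=2n^{3/4}$ and $\alpha=\beta/4$. We choose disjoint sets $W_p\subseteq K$, one for each point $p$, by placing each vertex in $W_p$ with probability $n^{-1/4}$. By Chernoff's bound, we may assume that $|W_p|\le m$ and that every vertex of $K$ has at least $\alpha m$ neighbours in each $W_p$. Let $W=\bigcup_pW_p$ and $K'=K\setminus W$.

Let $\rho=\alpha^2/4$. Split $G[W_p]$ repeatedly along cuts with $e(A,A')<\rho|A||A'|$, until all parts are $\rho$-cut-dense. At most $\rho m^2/2$ edges are cut. The parts of size at least $\alpha m/2$ are called \emph{hubs}, and there are at most $2/\alpha$ of them. A vertex in any other part meets at least $\alpha m/2$ cut edges, so there are at most $\alpha m/2$ such vertices. Hence each $x\in K'$ has at least $\alpha^2m/4$ neighbours in some hub $A_p(x)\subseteq W_p$. The \emph{type} of $x$ is the tuple $(A_p(x))_p$. The number $r$ of types is at most $(2/\alpha)^{q^2}\le n^{0.0001}$.

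Let $s$ be a multiple of $q^2$ with $n^{0.02}\le s\le2n^{0.02}$. For each $x\in K'$ and each $p$, choose $s/q^2$ disjoint subsets of $N(x)\cap A_p(x)$, each of size at least $n^{0.7}$. Lemma~\ref{lm:Gamma} and Chernoff's bound give a graph $\Gamma\subseteq G$ between $K'$ and $W$ such that
\begin{enumerate}[label=($\Gamma$\arabic*)]
\item each $x\in K'$ has $s/q^2$ neighbours in each $A_p(x)$;
\item $\Delta(\Gamma)\le2n^{0.3}$;
\item $\ce(\Gamma')\le\odd(\Gamma')+o(n)$ for all $\Gamma'\subseteq\Gamma$.
\end{enumerate}

\step{2}{Splitting into components}
A \emph{connector} is an edge, or a path of length two with midpoint in $B$, whose ends lie in $K'$ and have different types. Let $t=\lceil n^{0.002}\rceil$. Let $\cP$ be a maximal set of edge-disjoint connectors such that, for each pair of types, every vertex lies on at most $t$ members joining that pair. Then every vertex lies on at most $tr^2\le n^{0.003}$ members of $\cP$. Call two types \emph{adjacent} if at least $n^{1.001}$ members of $\cP$ join them.

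Let $S$ consist of $W$ and all vertices which lie on $t$ members of $\cP$ joining some non-adjacent pair. Then $|S|\le|W|+3r^2n^{0.999}\le n^{0.9993}$, so $r|S|=o(\beta n)$. Partition $K'\setminus S$ into at most $r$ sets $K_i$, according to the components of the adjacency graph on the types. Let $G_i$ consist of the edges which meet $K_i$ and lie in neither $\Gamma$ nor $\cP$.

By the maximality of $\cP$, no connector outside $S$ which is edge-disjoint from $\cP$ joins two different sets $K_i$. So the $G_i$ are edge-disjoint, and we may write $V(G_i)=K_i\cup B_i\cup S$ with disjoint sets $B_i\subseteq B\setminus S$. Each vertex of $K_i$ has degree at least $0.9\beta n$ in $G_i[K_i]$. Every edge outside $\Gamma$, $\cP$ and the $G_i$ lies inside $B\cup S$.

\step{3}{Decomposing the lines into paths}
Assign $W_p$ to $p$, and assign each vertex outside $W$ independently to a uniformly random point. The vertices assigned to $p$ form the \emph{cell} of $p$. We identify each line with the union of its cells. With high probability,
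\begin{enumerate}[label=(\alph*)]
\item each line contains at most $|K_i|/q+n^{2/3}$ vertices of each $K_i$;
\item in $G_i[K_i]$, each vertex has at least $\beta n/(2q^2)$ neighbours in each cell;
\item for each pair of adjacent types, each cell contains at least $n^{1.0005}$ members of $\cP$ joining that pair.
\end{enumerate}
Here (a) and (b) follow from Chernoff's bound. For (c), suppose that $N\ge n^{1.001}$ members join the pair. The number of them in a given cell has mean at least $N/q^6$ and variance at most $3tN$. So Chebyshev's inequality bounds the failure probability by $O(t/N)$, which suffices for a union bound. Fix an assignment satisfying (a)--(c).

Give each edge of $G_i$ to one line containing both its ends. This decomposes $G_i$ into graphs $G_{i,\ell}$, one for each line $\ell$. In $G_{i,\ell}[K_i\cap\ell]$, choose a maximal set of edge-disjoint paths of length two whose ends have even degree in $G_{i,\ell}$, such that no vertex is an end twice or a midpoint more than $t$ times. Remove these \emph{parity paths} from $G_{i,\ell}$.

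Consider a vertex of $K_i\cap\ell$ whose degree is still even. By (b), applied to another cell of $\ell$, it has at least $\beta n/(2q^2)-2t-n/t\ge\beta n/(3q^2)$ remaining neighbours in $K_i$ which are midpoints fewer than $t$ times. By maximality, these sets of neighbours are disjoint for different such vertices. So there are at most $3q^2/\beta\le n^{2/3}$ such vertices. By \eqref{eq:Lov} and (a), we can now decompose $G_{i,\ell}$ into at most
\[
M_i=\frac{|K_i|}{2q}+n^{2/3}+|B_i|+|S|
\]
paths, with each vertex an end of at most two. Over all $i$ and $\ell$ there are $O(n)$ paths.

We trim these paths one at a time. Let $U$ be the current set of vertices which are ends of $t$ paths already treated. Replace the next path by its longest subpath with both ends outside $B\cup S\cup U$, and discard it if there is no such subpath of positive length. At the end $|U|=O(n/t)$, so $B^*=B\cup S\cup U$ has size at most $b+o(n)$. The edges we have cut off all lie inside $B^*$, apart from at most one edge for each original end in $B^*$. The number of these exceptions is at most
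\[
2(q+1)(|B|+r|S|+|U|)=O(b)+o(n).
\]
The trimmed paths in $G_i$ have their ends in $K_i$, and each vertex is an end of at most $t$ of them.

\step{4}{Tying the paths into cycles}
Fix $i$ and a parallel class. For each line $\ell$ of this class, create $\lceil M_i/(q-1)\rceil$ empty groups which \emph{omit} $\ell$. For each line, at least $M_i$ groups do not omit it, and we place its paths in distinct such groups. Each group now consists of at most $q-1$ vertex-disjoint paths, all avoiding the omitted line. The total number of groups is at most
\begin{equation}\label{eq:groups}
\sum_iq(q+1)\Bigl(\frac{M_i}{q-1}+1\Bigr)\le(1+\eps)\frac n2+O(b)+o(n).
\end{equation}

Order the paths of each non-empty group cyclically. To form a cycle, we must join at most $q-1$ pairs of ends. We give each of these pairs a different cell of the omitted line. There are $O(n)$ pairs in total.

Consider a pair $x,x'\in K_i$ which has been given the cell of $p$. Choose a path of adjacent types from the type of $x$ to that of $x'$. For each of its edges, choose a new member of $\cP$ inside the cell which joins the two types. This is possible by (c). To complete a walk from $x$ to $x'$, it remains to bridge some gaps, each between two vertices $y,y'$ of the same type. For each gap, choose new edges $yw,y'w'$ of $\Gamma$ with $w,w'\in A_p(y)=A_p(y')$, and request a path from $w$ to $w'$ inside this hub.

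Each vertex of $K'$ needs at most $t+n^{0.003}=o(s)$ edges of $\Gamma$ in total, so these edges exist by ($\Gamma$1). By ($\Gamma$2), each vertex of $W$ appears in at most $2n^{0.3}$ requests. Every hub $A$ satisfies $\rho^3|A|/500\ge n^{0.7}$, so Lemma~\ref{lm:route} meets all requests by edge-disjoint paths.

We obtain edge-disjoint walks. The walk from $x$ to $x'$ contains a path from $x$ to $x'$ whose inner vertices lie in the cell of $p$. These paths turn each non-empty group into a cycle. Remove these cycles from $G$.

\step{5}{Covering the leftovers}
Let $F$ consist of the remaining edges of $\cP$ and of the parity paths. Then $\Delta(F)\le n^{0.004}$, and each edge of $F$ joins $K'$ to $K'\cup B$. Pair up the edges of $F$ at each vertex of $B$. Apart from at most $|B|$ edges, this decomposes $F$ into paths of length one or two with ends in $K'$. Each vertex of $K'$ still meets at least $s/2\ge n^{0.016}$ edges of $\Gamma$. Using these edges, Lemma~\ref{lm:cover} covers all but $o(n)$ edges of these paths by $o(n)$ cycles, which we remove.

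What remains is a graph $\Gamma'\subseteq\Gamma$, a graph on $B^*$, and a set $R$ of $O(b)+o(n)$ further edges. We have removed only cycles, so
\[
\odd(\Gamma')\le\odd(G)+|B^*|+2|R|=O(b)+o(n).
\]
By ($\Gamma$3) and Theorem~\ref{thm:EG}, the remainder decomposes into $O(b)+o(n)$ cycles and edges. Together with \eqref{eq:groups}, this proves the lemma.
\end{proof}

\subsection{Cycle decompositions}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}\/{\upshape(i)}]
We may assume that $\eps<1$. Let $c,C,d_0$ be given by Lemma~\ref{lm:dense}. Put $\eps'=\eps/C$, $\theta=c/4$ and $h=\lceil1/\eps'\rceil$. Let $\eta>0$ be sufficiently small in terms of $\eps'$ and $\theta$. Then choose integers $k_0,k_1,\dots,k_h,s,D$ in this order, each sufficiently large in terms of all earlier constants, with $s$ even.

In this proof, implied constants are absolute, and a quantity is \emph{negligible} if it is $O(\eps'n)$. It suffices to show that $\ce(G)\le(1/2+O(\eps))n$.

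\step{1}{Reserving a graph $\Gamma$}
Select each vertex independently with probability $s^{-13}$. Let $W$ consist of the selected vertices and all vertices with fewer than $s^{13}$ selected neighbours. As $D$ is large, $\mathbb E|W|\le2n/s^{13}$, so we may assume that $|W|\le n/s^{12}$. By Lemma~\ref{lm:Gamma}, there is a graph $\Gamma\subseteq G$ between $V(G)\setminus W$ and $W$ in which every vertex outside $W$ has degree $s$, and such that
\begin{equation}\label{eq:Gamma}
\ce(\Gamma')\le\odd(\Gamma')+6n/s\quad\text{for all }\Gamma'\subseteq\Gamma.
\end{equation}

\step{2}{Removing heavy cycles}
Call a cycle \emph{heavy} if, for some $a\ge k_0$, it has at least $a^{1+\eta}$ vertices whose current degree lies in $[k_0,a]$. Starting with $G\setminus E(\Gamma)$, remove heavy cycles for as long as possible. For each removed cycle, charge $d^{-1-\eta}$ to each of its vertices of current degree $d\ge k_0$. Each cycle is charged at least $1$ in total, and each vertex is charged at most once for each $d$. So we remove at most $n\sum_{d\ge k_0}d^{-1-\eta}\le\eps'n$ cycles.

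Let $H$ be the resulting graph. From now on, $d(v)$ always denotes the degree of $v$ in $H$. For all $a\ge k_0$,
\begin{equation}\label{eq:light}
\text{every cycle of $H$ has fewer than $a^{1+\eta}$ vertices $v$ with $k_0\le d(v)\le a$.}
\end{equation}
There are consecutive terms $k<k'$ of $k_0,\dots,k_h$ such that $Z_0=\{v:k\le d(v)<k'\}$ has size at most $\eps'n$. Let $X=\{v:d(v)<k\}$.

We next choose $a_1$ with $a_1\le k'\le a_1^{1+\theta}$, and put $a_{j+1}=a_j^{1+\theta}$ for $j\geq1$. Let
\[
Z=\{v:a_j^{1-3\eta}\le d(v)<a_j\text{ for some }j\ge2\}.
\]
If $\ln\ln a_1$ is chosen uniformly from its permitted range, then each vertex lies in $Z$ with probability at most $-\ln(1-3\eta)/\ln(1+\theta)\le\eps'$. So we may assume that $|Z|\le\eps'n$. Since $k'$ is large in terms of $k$,
\begin{equation}\label{eq:sum}
a_{j+1}^\eta\ge4a_j^\eta\quad\text{for all }j,\qquad\text{and}\qquad k\sum_ja_j^{-\eta}\le\eps'.
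\end{equation}
The \emph{scales} are $V_1=\{v:k\le d(v)<a_2\}$ and $V_j=\{v:a_j\le d(v)<a_{j+1}\}$ for $j\ge2$. Note that $Z_0\subseteq V_1$.

\step{3}{Covering the edges at $X$}
Let $L=\lceil k/\eps'\rceil$ and $t=\lceil k^32^L/\eps'\rceil$. Both $k'$ and $s$ are large in terms of $t$. Let $E_0$ be the set of edges of $H$ which meet $X$, so $|E_0|\le kn$. Let $Y$ be the set of vertices which meet more than $t$ of these edges. Then $Y\cap X=\emptyset$ and $|Y|\le kn/t$. Take the at most $t|W|$ edges of $E_0$ which meet $W\setminus Y$ as single edges. Each other edge of $E_0$ either joins $X\setminus W$ to $Y$ or avoids $Y\cup W$.

Let $J$ consist of the edges of the first kind, together with one edge of $\Gamma$ at each $x\in X\setminus W$ which meets an odd number of them. Applying Lemma~\ref{lm:twins} with classes $X\setminus W$ and $Y\cup W$ gives $\ce(J)\le|X|/2+O(\eps'n)$. Remove $J$.

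The edges of the second kind form a graph $F_0$ with $\Delta(F_0)\le t$. We apply Lemma~\ref{lm:cover} to them with $d=k'/2$. For an end $v\in X\cup Z_0$, let $E(v)$ consist of the remaining edges of $\Gamma$ at $v$. For any other end $v$, let $E(v)$ consist of the edges of $H\setminus E_0$ at $v$. We obtain a negligible number of cycles and single edges, which we remove.

Let $\Gamma'$ and $H'$ be what remains of $\Gamma$ and $H$. Then $H'$ misses at most $4kn$ edges of $H$. Since $G$ is Eulerian, each vertex of odd degree in $\Gamma'\cup H'$ lies in $Y\cup W$ or on one of the negligibly many single edges taken outside $J$. Moreover, the vertices of $X$ are isolated in $H'$, and the vertices outside $X\cup Z_0\cup W$ have the even degree $s$ in $\Gamma'$. So $\odd(\Gamma')$ and $\odd(H')$ are both negligible. By \eqref{eq:Gamma},
\begin{equation}\label{eq:bottom}
\ce(G)\le|X|/2+\ce(H')+O(\eps'n).
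\end{equation}

\step{4}{Separating the scales}
For $j\ge2$, let
\[
U_j=\{v:k\le d(v)<a_j^{1-3\eta}\}\quad\text{and}\quad T_j=\{v:d(v)\ge a_j\}.
\]
Let $\cP_j$ be a maximal set of vertex-disjoint paths of length two in $H$ with midpoint in $U_j$ and ends in $T_j$. Then $|\cP_j|<na_j^{-\eta}$. Otherwise, Lemma~\ref{lm:link} would give a cycle in $H$ with at least $a_j^{1-\eta}/200\ge a_j^{(1-3\eta)(1+\eta)}$ vertices of $U_j$, contrary to \eqref{eq:light}.

Let $S_j$ be the set of vertices covered by $\bigcup_{i\ge j}\cP_i$, and let $S_1=S_2$. Then $S_1\supseteq S_2\supseteq\cdots$, and $|S_j|\le4na_j^{-\eta}$ by \eqref{eq:sum}. By maximality, each vertex of $U_j\setminus S_j$ has at most one neighbour in $T_j\setminus S_j$.

For $x\notin X$, let $j(x)$ be the least $j\ge2$ with $x\in U_j\setminus S_j$. If $x\in V_i$, then $j(x)>i$. Let $F$ consist of the edges of $H'$ which join some $x$ to $T_{j(x)}\setminus S_{j(x)}$. We call $x$ the \emph{lower end} of such an edge; its other end lies in a higher scale. Each vertex is the lower end of at most one edge, so $|F|\le n$.

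Let $Y_j$ be the set of vertices which meet more than $a_j^\eta$ edges of $F$, so $|Y_j|\le2na_j^{-\eta}$. The set of \emph{guests} of scale $j$ is
\[
\Lambda_j=S_j\cup Y_j\cup(Z\cap V_{j-1}),
\]
where $V_0=\emptyset$. By \eqref{eq:sum}, $\sum_j|\Lambda_j|$ is negligible. An edge \emph{fits} scale $j$ if it has one end in $V_j$ and the other in $V_j\cup\Lambda_j$.

We claim that every edge $xy$ of $H'\setminus F$ fits some scale. Suppose that $x\in V_i$ and $y\in V_j$ with $i\le j$. The case $i=j$ is trivial. If $i<j<j(x)$, then $x\in S_j$ or $x\notin U_j$. In the latter case $x\in Z\cap V_{j-1}$, so in both cases $xy$ fits scale $j$. If $j\ge j(x)$, then $y\in T_{j(x)}$. As $xy\notin F$, we have $y\in S_{j(x)}\subseteq S_i$, so $xy$ fits scale $i$. This proves the claim.

An edge of $F$ with lower end in $V_i$ and other end in $Y_i$ also fits scale $i$. Let $F_i$ consist of the other edges of $F$ with lower end in $V_i$. Then $\Delta(F_i)\le a_i^\eta$. We cover $F_1,F_2,\dots$ in turn by Lemma~\ref{lm:cover}, taking $E(v)$ to be the set of unused edges of $H'\setminus F$ at $v$.

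These applications use at most $3n$ edges of $H'\setminus F$ in total. So at any time, all but at most $8kn$ edges of $H$ are unused edges of $H'\setminus F$. Call $v$ \emph{$i$-poor} if $d(v)\ge a_i$ but $|E(v)|<a_i/2$. At any time, at most $32kn/a_i$ vertices are $i$-poor. In round $i$, we first take the edges of $F_i$ which meet $Z_0$ or an $i$-poor vertex as single edges. We then apply Lemma~\ref{lm:cover} to the rest of $F_i$ with $d=a_i/2$. Only lower ends can lie in $Z_0$, so the total number of cycles and single edges is at most
\[
|Z_0|+\sum_i\bigl(32kna_i^{\eta-1}+300n(a_i/2)^{-1/4}\bigr).
\]
This is negligible by \eqref{eq:sum}. Let $H''$ be the remainder of $H'$. Then $\odd(H'')$ is negligible, and every edge of $H''$ fits some scale.

\step{5}{Decomposing each scale}
Decompose $H''$ into graphs $H_j$ on $V_j\cup\Lambda_j$ such that every edge of $H_j$ fits scale $j$. Let $b_j$ be the number of vertices of $H_j$ which have odd degree or degree less than $a_j/2$ in $H_j$. If $v\in V_j$ is not a guest of any scale, then all its edges in $H''$ lie in $H_j$. So it contributes to $b_j$ only if it has odd degree in $H''$, lies in $Z_0$, or is $j$-poor. Therefore
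\[
\sum_jb_j\le2\sum_j|\Lambda_j|+\odd(H'')+|Z_0|+\sum_j32kn/a_j,
\]
which is negligible.

Every edge of $H_j$ meets $V_j$. So, by \eqref{eq:light}, $H_j$ has no cycle longer than $L_j=\lceil2a_{j+1}^{1+\eta}\rceil$. Apply Lemma~\ref{lm:DFS}(i) with $M=\lceil a_{j+1}^{1+2\eta}\rceil$, and note that $L_j/M\le3\eps'$. We obtain pieces of order at most $3M\le(a_j/2)^{1+c}$ and of total order at most $(1+3\eps')|H_j|$. The vertices lying in more than one piece contribute at most $6\eps'|H_j|$ to this total. Every other vertex has the same degree in its piece as in $H_j$. Applying Lemma~\ref{lm:dense} to each piece with $d=a_j/2$, we get
\[
\ce(H_j)\le(1/2+\eps)(1+3\eps')|H_j|+C\bigl(b_j+6\eps'|H_j|\bigr).
\]
We have $\sum_j|H_j|\le n-|X|+O(\eps'n)$ and $C\eps'=\eps$. So $\ce(H')\le(n-|X|)/2+O(\eps n)$, and \eqref{eq:bottom} completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

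To \emph{glue} two disjoint graphs means to identify a vertex of one with a vertex of the other. Every cycle of the resulting graph lies in one of the two.

\subsection{Proof of Theorem~\ref{thm:cycles}(ii)}

Let $D_1$ be an even integer for which part (i) holds with $\eps/2$, and let $D$ be much larger. By removing cycles from $G$ until none is left, we find a forest $F$ such that $G\setminus E(F)$ is Eulerian. The number $b$ of vertices of degree less than $D_1$ in $G\setminus E(F)$ is at most $2n/(D-D_1)$. Glue a copy of $K_{D_1+1}$ to each of them, and apply part (i). This gives
\[
\ce(G)\le n+(1/2+\eps/2)(n+D_1b)\le(3/2+\eps)n.\pushQED{\qed}\qedhere\popQED
\]

\subsection{Some remarks on Theorem~\ref{thm:cycles}}

Disjoint complete graphs of large odd order show that the constant $1/2$ is optimal. For the constant $3/2$, consider $K_{2k+1,N}$ with $N$ much larger than $k$, as in \cite{Erd}. At least $N$ single edges are needed for parity reasons, and no cycle is longer than $4k+2$. So $\ce(K_{2k+1,N})\ge N+kN/(2k+1)$.

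The two natural strengthenings of Theorem~\ref{thm:cycles}(i) are to make $D$ independent of $\eps$, and to remove the error term. Each amounts to the full conjecture, the second one even for linear minimum degree.

\begin{prop}\label{prop:equiv}
Each of the following statements is equivalent to Conjecture~\ref{conj:Hajos}.
\begin{enumerate}[label=\upshape(\roman*)]
\item There is $D$ such that $\cn(G)\le n/2+o(n)$ for Eulerian graphs $G$ on $n$ vertices with $\delta(G)\ge D$.
\item For each $\alpha>0$ and all large $n$, every Eulerian graph $G$ on $n$ vertices with $\delta(G)\ge\alpha n$ satisfies $\cn(G)\le\lfloor(n-1)/2\rfloor$.
\end{enumerate}
\end{prop}

\begin{proof}
The conjecture clearly implies both statements. For Eulerian $G$, let $x(G)=\cn(G)-(|G|-1)/2$. This quantity is additive under gluing, and it is non-negative for complete graphs of odd order. Suppose that $H$ is a counterexample to the conjecture, so $x(H)\ge1/2$. Obtain $H_m$ by gluing a copy of $K_{2m+1}$ to every vertex of $H$. Then $|H_m|=(2m+1)|H|$, $\delta(H_m)\ge2m$ and $x(H_m)\ge1/2$. Letting $m\to\infty$ refutes (ii). Now fix $m$ with $2m\ge D$, and glue many copies of $H_m$ together. The resulting graphs $G$ satisfy $x(G)\ge|G|/(2|H_m|)$, which refutes (i).
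\end{proof}

Our proof gives a very large value of $D$ in terms of $\eps$. It would be interesting to know whether a polynomial dependence is possible, as it is for paths. We also do not know whether the logarithm in Theorem~\ref{thm:paths} can be removed. This would follow from Conjecture~\ref{conj:Gallai}, since a graph of minimum degree $\delta$ has at most $n/(\delta+1)$ components.

\end{document}
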